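\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{notation}[thm]{Notation}
\newtheorem{beginthm}{Theorem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\h}{\mathcal{H}}

\begin{document}

\title{PCF spaces of every height below $\omega_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a forcing poset with finite conditions which adds a compact
scattered topology on $\omega_3+1$, together with a club in each ordinal
below $\omega_3$ of uncountable cofinality. The clubs are added by a side
condition product. We use this poset to prove that, consistently, for
every limit ordinal $\theta<\omega_4$ there is a topology on $\theta+1$
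with the closure properties of the pcf operator from which Shelah derived
his bound on $2^{\aleph_\omega}$. So these properties cannot yield a bound
smaller than $\aleph_{\omega_4}$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Suppose that $\aleph_\omega$ is a strong limit, and write
$2^{\aleph_\omega}=\aleph_{\theta+1}$. If we identify $\aleph_{\alpha+1}$
with $\alpha$, then the pcf operator becomes the closure operator of a
compact Hausdorff topology on $\theta+1$ with the following properties:
\begin{enumerate}
\item[(P1)] every initial segment is open, so every nonempty closed set
has a maximum;
\item[(P2)] $\omega$ is dense, and the closure of an interval is an
interval;
\item[(P3)] any point in the closure of a set is in the closure of a
countable subset of it;
\item[(P4)] every $\nu\le\theta$ of uncountable cofinality has a club
subset whose closure is contained in $\nu+1$.
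\end{enumerate}
Call any compact Hausdorff topology satisfying (P1)--(P4) a \emph{PCF
space on $\theta+1$}. Shelah's theorem that
$2^{\aleph_\omega}<\aleph_{\omega_4}$ is proved by showing that if there
is a PCF space on $\theta+1$, then $\theta<\omega_4$
(\cite{shelah}; see also \cite{bm}).

It is natural to ask whether a better argument could obtain
$\theta<\omega_3$ from the same properties. This question led to the
construction of abstract PCF structures. Jech and Shelah \cite{js} built
one of height $\omega_1$ in \textsf{ZFC}, Ruyle \cite{ruyle} forced one of
height $\omega_2$, and Er-rhaimini and Veli\v{c}kovi\'c \cite{ev} obtained
the consistency of all heights below $\omega_3$.

There are two obstacles at $\omega_3$. The first is that a very tall
compact scattered space with countably many isolated points is needed.
The method of Baumgartner and Shelah \cite{bs}, as extended by
Mart\'{\i}nez \cite{martinez}, reaches only heights below $\omega_3$
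(see the discussion in \cite{jsss}). The second is specific to PCF spaces.
A club guessing sequence on the ordinals below $\omega_2$ of cofinality
$\omega_1$ lowers Shelah's bound to $\omega_3$. So along with the space we
have to add $\omega_3$ many clubs of $\omega_2$ which escape all guessing,
while maintaining (P3). We show that this can be done.

\begin{beginthm}
Assume $V=L$. Then there is a cardinal preserving generic extension in
which, for every limit ordinal $\theta<\omega_4$, there is a PCF space on
$\theta+1$.
\end{beginthm}

Thus $\omega_4$ is the exact bound provable from (P1)--(P4). The theorem
says nothing about the actual value of $2^{\aleph_\omega}$. Also, the PCF
structures of \cite{js} and \cite{ev} come with a transitive system of
generators. In Shelah's proof transitivity serves to establish (P3). We
verify (P3) directly, and we do not claim that our spaces have transitive
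generators.

The plan of the forcing is taken from Krueger's paper \cite{krueger} on
the approachability ideal. There $\kappa^+$ many objects are added by a
product whose factors share one side condition, each factor obeying only
those models which contain its index. Conditions are amalgamated over
simple models, and the remainder points of pairs of models are prepared in
advance. In our poset the factor with index $\xi$ adds the $\xi$-th
Cantor--Bendixson level of the space and a club in $\xi$. The factors are
no longer independent, because the space has to be compact, and we control
their interaction using Todorcevic's walks \cite{walks}.

Part 1 develops the side conditions. Adding clubs to $\omega_2$ with finite
conditions is due to Friedman \cite{friedman} and Mitchell \cite{mitchell}.
Simple models and the flags of Section 3 are adaptations of devices from
\cite{mitchell} and \cite{gk}, as is the order type argument in Lemma
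\ref{Nops}. We allow any finite subset of a fixed stationary family of
countable models in a side condition, as do Jakob and Krueger \cite{jk}.

Part 2 defines the poset, derives a PCF space on $\omega_3+1$ from an
amalgamation property, and then proves that property for models of sizes
$\omega$, $\omega_1$, and $\omega_2$ simultaneously. Part 3 passes from
$\omega_3$ to all heights below $\omega_4$ by means of Fedorchuk's
resolutions \cite{fedorchuk}.

\part{Background}

\section{Preliminaries}

The ground model is $L$. Let $\kappa:=\omega_2$ and $\lambda:=\omega_3$.
For any set $Z$, $\sup(Z)$ denotes the least ordinal \emph{strictly} above
all members of $Z\cap\lambda$. For $\alpha\le\lambda$, let
$$
Z(\alpha):=\min\bigl(((Z\cap\lambda)\cup\{\lambda\})\setminus\alpha\bigr).
$$
An ordinal $\eta$ is a \emph{top} of $Z$ if $\sup(Z\cap\eta)=\eta$, and a
\emph{limit point} of $Z$ if in addition it is a nonzero limit ordinal. Let
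$\lim(Z)$ be the set of limit points of $Z$ below $\sup(Z)$.

\begin{notation}
Fix a $\Box_{\omega_2}$-sequence $\langle C_\xi:\xi<\lambda\rangle$, with
$C_{\xi+1}=\{\xi\}$, and a $\Box_{\omega_1}$-sequence
$\langle C^*_\tau:\tau<\kappa\rangle$. Let $c_\xi(j)$ be the $j$-th element
of $C_\xi\cup\{\xi\}$. For a limit ordinal $\delta<\lambda$ with
$\cf(\delta)\le\omega_1$, let $F_\delta:=c_\delta[C^*_{\ot(C_\delta)}]$.
\end{notation}

So $F_\delta$ is club in $\delta$ and has order type at most $\omega_1$.
For $\alpha<\beta<\lambda$, the \emph{walk} from $\beta$ to $\alpha$ is the
finite sequence given by $\beta_0=\beta$ and
$\beta_{i+1}=C_{\beta_i}(\alpha)$, ending at $\alpha$. We use the function
$\rho$ of \cite[Section 7.3]{walks}. It is defined by
$\rho(\alpha,\alpha)=0$ and
$$
\rho(\alpha,\beta)=\max\{\ot(C_\beta\cap\alpha),\
\rho(\alpha,C_\beta(\alpha)),\
\rho(\xi,\alpha):\xi\in C_\beta\cap[\Lambda,\alpha)\},
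$$
where $\Lambda$ is the largest limit point of $C_\beta$ which is at most
$\alpha$, or $0$ if there is none.

\begin{lemma}\label{rho}
Let $\alpha<\beta<\gamma<\lambda$.
\begin{enumerate}
\item $\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\}$
and
$\rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}$.
\item $\rho(\alpha,\beta)\ge\ot(C_\beta\cap\alpha)$, with equality if
$\alpha\in\lim(C_\beta)$, and $\rho(\alpha,\cdot)$ does not increase along
the walk from $\beta$ to $\alpha$.
\item If $\beta\in\lim(C_\gamma)$, then
$\rho(\alpha,\beta)=\rho(\alpha,\gamma)$.
\item If $0<\delta\le\eta<\lambda$, then there is $c<\kappa$ such that
$\rho(\xi,\eta)=\max\{\rho(\xi,\delta),c\}$ for all $\xi$ in a nonempty
final segment of $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is Todorcevic's subadditivity lemma \cite[Section 7.3]{walks}, and (2)
and (3) are read off from the definition. (4) is trivial for successor
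$\delta$. For limit $\delta$ use induction on $\eta$. By (3) we may assume
that $C_\eta\cap\delta$ is bounded in $\delta$. Then for large
$\xi<\delta$, $\rho(\xi,\eta)$ is the maximum of a constant,
$\rho(\xi,C_\eta(\delta))$, and $\rho(\zeta,\xi)$ for finitely many fixed
$\zeta$. The inductive hypothesis applies to the second term, and by (1),
$\max\{\rho(\zeta,\xi),\rho(\xi,\delta)\}=
\max\{\rho(\zeta,\delta),\rho(\xi,\delta)\}$.
\end{proof}

For $\eta<\lambda$ and $0<j<\kappa$, the set
$B(\eta,j):=\{\xi<\eta:\rho(\xi,\eta)<j\}$ is a \emph{ball of radius $j$}.

\begin{lemma}\label{balls}
Let $H$ be a ball of radius $j$.
\begin{enumerate}
\item $|H|\le\omega_1$.
\item If $\delta$ is a member or a top of $H$, then
$H\cap\delta=B(\delta,j)$. In particular, initial segments of $H$ are balls
of radius $j$.
\item If $\delta$ is a limit point of $H$, then $\ot(C_\delta)\le j$ and
$\lim(C_\delta)\subseteq H$.
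\item If $\cf(\xi)=\kappa$ and $j$ is a limit ordinal, then
$B(\xi,j)=B(c_\xi(j),j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A member $\xi$ of $B(\eta,j)$ is determined by the finitely many ordinals
$\ot(C_{\eta_i}\cap\xi)<j$ arising along the walk from $\eta$. This gives
(1). (2) follows from Lemma \ref{rho}(1,4), and then (3) and (4) follow
from Lemma \ref{rho}(2,3).
\end{proof}

For $0<j<\kappa$, let $b(j)$ be the least $\beta$ such that $L_\beta$
contains a surjection of $\omega_1$ onto $j$. Given $\xi<\lambda$, club many
$j$ have the form $P\cap\kappa$, where $P\prec(L_\lambda,\in,\rho)$ has size
$\omega_1$ and $\omega_1\cup\{\xi\}\subseteq P$. For such $j$ we have
$B(\xi,j)\subseteq P$, and $P$ collapses to some $L_\beta$ in which
$j=\omega_2$. Hence $\ot(B(\xi,j))<b(j)$. Fix a club
$E^0_\xi\subseteq\kappa$ of such $j$.

\begin{notation}
Let $E_\xi$ be the set of limit points below $\kappa$ of the club
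$$
\{j\in E^0_\xi: j\in E^0_{\xi'}\text{ for all }\xi'\in B(\xi,j)\}.
$$
For $j<\kappa$, let $T_j:=\{\xi<\lambda:j\in E_\xi\}$.
\end{notation}

We need three properties of these sets. If $\xi\in T_j$, then
$B(\xi,j)\subseteq T_j$. A ball of radius $j$ contained in $T_j$ has order
type at most $b(j)$. Every member of $E_\xi$ of uncountable cofinality is a
limit point of $E_\xi$.

\section{Models}

Let $\mathcal A$ be the structure $(H(\lambda),\in)$ expanded by a
well-ordering and the objects fixed in Section 1.

\begin{lemma}\label{elem}
Let $Z\prec\mathcal A$, $\gamma\in Z\cap\lambda$, and $\alpha<\gamma$.
\begin{enumerate}
\item If $C_\gamma(\alpha)=c_\gamma(j)\notin Z$, then
$Z(\alpha)=c_\gamma(Z(j))\in\lim(C_\gamma)\cup\{\gamma\}$. Hence
$\rho(\alpha,Z(\alpha))=\rho(\alpha,\gamma)$.
\item In any case $\rho(\alpha,Z(\alpha))\le\rho(\alpha,\gamma)$.
\item Let $j$ be a limit ordinal and $G\in Z$ a ball of radius
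$k\in Z\cap j$. If $G\cap Z\subseteq B(\gamma,j)$, then
$G\subseteq B(\gamma,\sup(Z\cap j))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\epsilon:=Z(\alpha)$, a limit ordinal. We have
$c_\gamma(j)<\epsilon$, for otherwise
$c_\gamma(j)=C_\gamma(\epsilon)\in Z$. So $\sup(C_\gamma\cap\epsilon)$ is a
member of $Z$ in $(\alpha,\epsilon]$, and therefore equals $\epsilon$. The
index of $\epsilon$ is in $Z$, and by minimality it is $Z(j)$.

(2) If $\alpha\notin Z$, apply (1) at the step where the walk from $\gamma$
to $\alpha$ first leaves $Z$.

(3) Assume $G\ne\emptyset$. By elementarity $\delta:=\sup(G)\le\gamma$, and
$G=B(\delta,k)$. Choose in $Z$ a constant $c$ and a final segment of
$\delta$ as in Lemma \ref{rho}(4) for $\delta\le\gamma$. This segment meets
$G\cap Z$, so $c<j$. By subadditivity,
$\rho(\xi,\gamma)\le\max\{k,c\}\in Z\cap j$ for all $\xi\in G$.
\end{proof}

\begin{definition}
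A \emph{model} is a set $M\prec\mathcal A$ of size less than $\lambda$ such
that, letting $\delta:=\sup(M)$ and $\tau:=\sup(M\cap\kappa)$, we have that
$\ot(C_\delta)=\tau$, the set $M\cap\lim(C_\delta)$ is cofinal in $\delta$,
and one of the following holds:
\begin{enumerate}
\item $M$ is countable, $C^*_\tau\subseteq M$, and
$\ot(C^*_\tau)=M\cap\omega_1$;
\item $|M|=\omega_1$, $\omega_1\subseteq M$, and $\cf(\tau)=\omega_1$;
\item $\kappa\subseteq M$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{exist}
Let $\chi$ be a large regular cardinal and $x\in H(\chi)$. For each of the
sizes $\omega$, $\omega_1$, $\kappa$, there is $M'\prec H(\chi)$ of that
size such that $x\in M'$ and $M'\cap H(\lambda)$ is a model.
\end{lemma}

\begin{proof}
Add a well-ordering to $H(\chi)$, and take elementary substructures $Q$,
$P$, $N$ containing $x$ and $\mathcal A$ as follows. Let $Q$ have size
$\kappa$, with $\delta:=Q\cap\lambda$ an ordinal of cofinality $\kappa$.
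Let $P$ have size $\omega_1$, with $\omega_1\cup\{\delta\}\subseteq P$ and
$\nu:=P\cap\kappa$ of cofinality $\omega_1$. Let $N$ be countable and
contain $\delta$ and $\nu$. Then $\sup(P\cap Q)=c_\delta(\nu)$ and
$\sup(N\cap P\cap Q)=c_\delta(\sup(N\cap\nu))$, and $\sup(N\cap\nu)$ is the
$(N\cap\omega_1)$-th element of $C^*_\nu$. By coherence, $Q$, $P\cap Q$, and
$N\cap P\cap Q$ are as required.
\end{proof}

\begin{lemma}\label{limit}
Let $\delta$ be a limit point of a model $M$.
\begin{enumerate}
\item If $\delta\notin M$, then $M\cap\lim(C_\delta)$ is cofinal in
$\delta$.
\item $M\cap C_\delta$ is cofinal in $\delta$, and for $j<\ot(C_\delta)$,
$c_\delta(j)\in M$ iff $j\in M$.
\item If $M$ is uncountable and $\delta\notin M$, then
$\cf(\delta)>\omega$.
\item If $M$ is countable, then $F_\delta\subseteq M$ and
$\ot(F_\delta)\le M\cap\omega_1$, with equality when $\delta\notin M$.
\end{enumerate}
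\end{lemma}

\begin{proof}
This is clear if $\delta\in M$, so assume not. If
$\mu:=M(\delta)<\lambda$, then $\cf(\mu)>\omega$,
$C_\delta=C_\mu\cap\delta$, and $\ot(C_\delta)=\sup(M\cap\ot(C_\mu))$.
Together with the definition of a model, which covers $\mu=\lambda$, this
gives (1)--(3). For (4), $\tau:=\ot(C_\delta)$ is a limit point of $M$ which
is not in $M$. If $M(\tau)<\kappa$, then
$C^*_\tau=C^*_{M(\tau)}\cap M$, and otherwise the definition applies. In
either case $C^*_\tau$ is a subset of $M$ of order type $M\cap\omega_1$.
\end{proof}

For models $M$ and $N$ with $N$ countable, write $M\le N$ if
$M\cap\omega_1\subseteq N$. This implies that $M$ is countable.

\begin{lemma}\label{compare}
Let $M$ and $N$ be models with $N$ countable.
\begin{enumerate}
\item If $M\le N$, then $M\cap N\cap\kappa$ is an initial segment of
$M\cap\kappa$.
\item Suppose that $\delta\notin M$ is a limit point of both $M$ and $N$.
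Then $M\le N$ and $M\cap C_\delta\subseteq N$. If $\delta<\kappa$ or
$\delta=\sup(M)$, then $M\cap\delta\subseteq N$.
\item If $M\not\le N$, then $M\cap N\cap\lambda\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\beta<\lambda$, let $e_\beta$ be the least surjection onto $\beta$
from $\omega_1$ if $\beta<\kappa$, and from $\kappa$ otherwise. (1) follows
by applying $e_\beta$ for $\beta\in M\cap N\cap\kappa$.

(2) Since $\cf(\delta)=\omega$, Lemma \ref{limit} shows that $M$ is
countable, $M\le N$, and $F_\delta\subseteq M\cap N$. So $M\cap N$ is
cofinal in $\delta$ and in $\ot(C_\delta)$. By (1),
$M\cap\ot(C_\delta)\subseteq N$, and the assertions follow from Lemma
\ref{limit}(2) and the maps $e_\beta$.

(3) Let $Z:=M\cap N\cap\lambda$. By (2), $\delta:=\sup(Z)$ and
$\tau:=\sup(Z\cap\kappa)$ are in $M$, and so is $N\cap\omega_1$. Now
$Z\cap\kappa$ is the union of the sets $e_\beta[N\cap\omega_1]$ for
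$\beta\in F_\tau$, and $Z$ is the union of the sets $e_\beta[Z\cap\kappa]$
for $\beta\in F_\delta\setminus\kappa$.
\end{proof}

\begin{lemma}\label{finite}
Let $\mathcal Z$ be a finite set of models, at most one of them
uncountable. Let $h$ assign to each $\delta\le\lambda$ a finite subset of
$\delta+1$. Then any finite subset of $\lambda+1$ is contained in a finite
set $L\subseteq\lambda+1$ such that for all $\alpha\in L$:
$h(\alpha)\subseteq L$, $Z(\alpha)\in L$ for $Z\in\mathcal Z$, and
$C_\xi(\alpha)\in L$ for $\xi\in L\cap(\alpha,\lambda)$.
\end{lemma}

\begin{proof}
Allow $\mathcal Z$ to contain sets of the form $C_\xi$ as well. If several
members of $\mathcal Z$ are cofinal in a limit ordinal $\delta$, then so is
their intersection. Indeed, if $\cf(\delta)=\omega$, then they all contain
$F_\delta$. Otherwise at most one of them is a model, and Lemma
\ref{limit}(2) applies.

We prove by induction on $\delta\le\lambda$, for all $\mathcal Z$, that any
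finite $a\subseteq\delta+1$ extends to a finite $L$ with maximum $\delta$
which is as required, except that values $Z(\alpha)>\delta$ are ignored.
Add $C_\delta$ to $\mathcal Z$ if $\delta<\lambda$. Choose
$\epsilon<\delta$ with $(a\cup h(\delta))\cap\delta\subseteq\epsilon+1$ such
that each $Z\in\mathcal Z$ either contains $\epsilon$ or misses
$[\epsilon,\delta)$. Apply the inductive hypothesis to $\epsilon$ and
$(a\cup h(\delta))\cap\delta$, and add $\delta$ to the resulting set.
\end{proof}

\section{Flags and side conditions}

\begin{definition}
A \emph{flag} is a pair $(H,j)$, where $j<\kappa$ is a limit ordinal, called
the \emph{index}, and $H\subseteq T_j$ is a ball of radius $j$. Suppose that
$N$ is a model with $N(j)<\kappa$. Let $\eta:=N(\sup(H\cap N))$ and
$j^-:=\sup(N\cap j)$, and define
$$
H^N:=B(\eta,N(j)),\qquad H_N:=B(\eta,j^-)\cap T_{j^-}.
$$
The pairs $(H^N,N(j))$ and $(H_N,j^-)$ are the \emph{$N$-traces} of
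$(H,j)$. If $N(j)=\kappa$, then $(H,j)$ has no $N$-traces.
\end{definition}

A flag $(H,j)$ will be a promise that $c_\xi(j)$ belongs to the club added
to $\xi$, for every $\xi\in H$ of cofinality $\kappa$.

\begin{lemma}\label{trace}
In the above situation:
\begin{enumerate}
\item $\eta<\lambda$, both $N$-traces are flags, $H^N\in N$, and
$H^N\cap N=H\cap N\subseteq H_N\subseteq H^N$;
\item if $G\in N$ is a ball of radius in $N\cap j$ and $G\cap N\subseteq H$,
then $G\cap T_{j^-}\subseteq H_N$;
\item if $(G,k)$ is a flag, $N(k)=N(j)$, and $G\cap N\subseteq H$, then
$G^N\subseteq H^N$ and $G_N\subseteq H_N$;
\item if $\beta\in N\cap\lambda$, then $(H\cap\beta)^N=H^N\cap\beta$ and
$(H\cap\beta)_N=H_N\cap\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\eta_0:=\sup(H\cap N)$, so $H\cap\eta_0=B(\eta_0,j)$. If
$\eta_0=\sup(N)$, then $\sup(N\cap\kappa)=\ot(C_{\eta_0})\le j$, which is
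false. So $\eta<\lambda$, and $\eta_0\in\lim(C_\eta)\cup\{\eta\}$. For
$\xi\in N\cap\eta$, the ordinal $\rho(\xi,\eta_0)=\rho(\xi,\eta)$ is in $N$,
so it is below $j$ iff it is below $N(j)$ iff it is below $j^-$. For
$\xi\in H\cap N$, the club $E_\xi\in N$ contains $j$, and hence contains
$N(j)$ and $j^-$. By elementarity, $H^N\subseteq T_{N(j)}$. Finally, $H_N$
is an initial segment of $B(\eta,j^-)$.

(2) is Lemma \ref{elem}(3). In (3) and (4), the statements about upper
traces follow from (1) and elementarity. Those about lower traces follow
from (2), since a ball $B(\eta',j^-)$ with $\eta'\in N$ is the union of the
balls $B(\eta',k)\in N$ for $k\in N\cap j$.
\end{proof}

\begin{lemma}\label{finflags}
The closure of a finite set of flags under $N$-traces, for $N$ in a finite
set of countable models, is finite.
\end{lemma}

\begin{proof}
By Lemma \ref{finite}, the indices generate a finite set $J$ under the maps
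$j\mapsto N(j)$ and $j\mapsto\sup(N\cap j)$. Apply that lemma again, putting
into $h(\eta)$ the ordinals $\sup(B(\eta,j)\cap N)$ and
$\sup(B(\eta,j)\cap T_j)$ for $j\in J\cap\kappa$. We get a finite $L$ such
that the flags $(B(\eta,j),j)$ with $\eta\in L$ and $j\in J$ include the
given ones and are closed under traces.
\end{proof}

Given a finite set $\h$ of flags, let
$\Delta(j):=\bigcup\{H:(H,j)\in\h\}$. If $\xi\in\Delta(j)$, then
$B(\xi,j)\subseteq\Delta(j)$. It follows that a nonempty subset of
$\Delta(j)$ which lies in a ball of radius at most $j$ is contained in a
single $H$ with $(H,j)\in\h$.

\begin{definition}\label{side}
A \emph{side condition} is a pair $(A,\h)$, where $A$ is a finite set of
countable models and $\h$ is a finite set of flags, satisfying:
\begin{enumerate}
\item if $N\in A$ and $(H,j)$ is an $N$-trace of a member of $\h$, then
$H\subseteq\Delta(j)$;
\item if $N,N'\in A$, then
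$N\cap N'\cap\lambda\subseteq\Delta(\sup(N\cap N'\cap\kappa))$.
\end{enumerate}
For $\xi<\lambda$, define the finite set $D_\xi\subseteq\xi$ by
$$
D_\xi:=\begin{cases}
\{c_\xi(j):\xi\in\Delta(j)\}&\text{if }\cf(\xi)=\kappa,\\
\{\sup(N\cap\xi):\xi\in N\in A\}&\text{if }\cf(\xi)=\omega_1,\\
\emptyset&\text{otherwise.}
\end{cases}
$$
The side condition is \emph{ready for} a model $M$ if either $M\in A$, or
$|M|=\omega_1$ and $M\cap\lambda\subseteq\Delta(M\cap\kappa)$, or
$|M|=\kappa$.
\end{definition}

If $\cf(\xi)=\omega_1$ and $\xi\in N\in A$, then $\sup(N\cap\xi)$ is the
$(N\cap\omega_1)$-th element of $F_\xi$.

\begin{lemma}\label{ready}
Suppose that $(A,\h)$ is ready for $M$.
\begin{enumerate}
\item Definition \ref{side}(1) holds with $M$ in place of $N$.
\item If $\xi\in M\cap\Delta(j)$, then $\xi\in\Delta(\sup(M\cap j))$, and
$\xi\in\Delta(M(j))$ if $M(j)<\kappa$.
\item If $K,N\in A$ and $M\not\le N$, then
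$K\cap N\cap M\cap\lambda\subseteq\Delta(\sup(K\cap N\cap M\cap\kappa))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M$ is uncountable and $M(j)<\kappa$, then $j\in M$ and
$H^M=H\cap M$. This gives (1), and (2) follows, using readiness and
Definition \ref{side}(2) when $M(j)=\kappa$. For (3), let $N_0$ be
$\le$-least among $K$ and $N$. The sets $K\cap N\cap\kappa$ and
$N_0\cap M\cap\kappa$ are initial segments of $N_0\cap\kappa$, so
$K\cap N\cap M\cap\kappa$ is one of them. Definition \ref{side}(2) applies,
unless $|M|=\omega_1$ and it is the second. In that case apply (2) to $N_0$
and $j=M\cap\kappa$.
\end{proof}

The next lemma says that the remainder points of two models are promised on
their intersection.

\begin{lemma}\label{remainder}
Let $M\le N$ be in $A$ and $\sup(M\cap N\cap\kappa)\le k<\kappa$.
\begin{enumerate}
\item If $k$ is a member or limit point of $N$ and $M(k)<\kappa$, then
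$M\cap N\cap\lambda\subseteq\Delta(M(k))$.
\item If $k\in M$ and $N(k)<\kappa$, then
$M\cap N\cap\lambda\subseteq\Delta(N(k))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_0:=M(\sup(M\cap N\cap\kappa))$, $n_i:=N(m_i)$, and
$m_{i+1}:=M(n_i)$. This sequence increases strictly while it is below
$\kappa$. By Definition \ref{side}(2) and Lemma \ref{ready}(2), each term
$j<\kappa$ satisfies $M\cap N\cap\lambda\subseteq\Delta(j)$. As $\h$ is
finite, the sequence reaches $\kappa$. In (1), either $k\le m_0$ or
$n_i\le k\le m_{i+1}$ for some $i$, so $M(k)$ is a term. In (2),
$m_i\le k<n_i$ for some $i$, so $N(k)=n_i$.
\end{proof}

\part{The Forcing}

\section{The forcing poset}

A \emph{point} is a pair $u=(\alpha,n)\in\lambda\times\omega$, and its
\emph{level} is $\ell(u):=\alpha$. Let $o_\alpha:=(\alpha,0)$. There is one
more point $\infty=o_\lambda$, of level $\lambda$.

\begin{definition}
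A \emph{frame} consists of a finite set $X\subseteq\lambda\times\omega$,
with set of levels $L$, such that $o_\alpha\in X$ for all $\alpha\in L$,
together with a \emph{value} $u^\xi\in X$ of level $\xi$ for each $u\in X$
and $\xi\in L\setminus\ell(u)$. We require that $u^{\ell(u)}=u$.

The \emph{completion} of the frame has in addition the points $o_\alpha$ for
$\alpha\le\lambda$ not in $L$. Its remaining values are $u^\xi:=o_\xi$ for
$\xi\notin L$, and $o_\alpha^\xi:=o_{L(\alpha)}^\xi$ for $\alpha\notin L$
and $\xi\in L\setminus\alpha$.
\end{definition}

The value $u^\xi$ will be the unique point of level $\xi$ whose canonical
neighborhood contains $u$. The \emph{type} of $u$ over a set
$Y\subseteq\lambda\times\omega$ is the set of $x\in Y$ such that
$\ell(u)\le\ell(x)$ and $u^{\ell(x)}=x$. The type of $\infty$ is empty. Say
that $u$ \emph{respects $Z$ at $\xi$} if
$$
(u^{Z(\ell(u))})^\xi=u^\xi.
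$$

\begin{definition}\label{poset}
A \emph{precondition} $p$ consists of a frame, with points $X_p$ and levels
$L_p$, and a side condition $(A_p,\h_p)$, with associated sets $\Delta_p(j)$
and $D^p_\xi$. We require that in the completion of the frame, whenever
$\ell(u)<\xi<\lambda$:
\begin{enumerate}
\item $u$ respects $C_\xi$ at $\xi$;
\item $u$ respects $N$ at $\xi$, for every $N\in A_p$ with $\xi\in N$;
\item if $\alpha\in D^p_\xi$, then $o_\alpha^\xi=o_\xi$.
\end{enumerate}
It is a \emph{condition} if for all $\alpha,\xi\in L_p$ and $N\in A_p$, we
have that $D^p_\xi\subseteq L_p$, $N(\alpha)\in L_p\cup\{\lambda\}$, and
$C_\xi(\alpha)\in L_p$ when $\alpha<\xi$.

For a precondition $q$ and a condition $p$, let $q\le p$ if:
\begin{enumerate}
\item[(a)] $A_p\subseteq A_q$, $\h_p\subseteq\h_q$, $X_p\subseteq X_q$, and
the values in the frame of $p$ are retained;
\item[(b)] each $u\in X_q$ has the same type over $X_p$ as some member of
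$X_p\cup\{\infty\}$;
\item[(c)] if $\xi\in L_p$ and $\alpha\in D^q_\xi$, then
$L_p(\alpha)\in D^p_\xi\cup\{\xi\}$.
\end{enumerate}
Let $\p$ be the set of conditions with this ordering.
\end{definition}

The ordering is transitive. Clause (b) will make the space compact, and
clause (c) will make the sets $\bigcup_p D^p_\xi$ closed. Requirements
(1)--(3) are trivial when $\xi\notin L_p$. We use the following observation
repeatedly.
\begin{enumerate}
\item[$(*)$] Suppose that $\ell(y)<\ell(x)$ and $y^\xi=x^\xi$ for all
$\xi\ge\ell(x)$. Let $\epsilon:=Z(\ell(y))\le\xi$. If
$\epsilon\ge\ell(x)$, then $y$ respects $Z$ at $\xi$ iff $x$ does. If
$\epsilon<\ell(x)$, then $y$ respects $Z$ at $\xi$ provided that
$y^\epsilon$ has the same values as $y$ from level $\epsilon$ on.
\end{enumerate}
Applied to $y=o_\alpha$ and $x=o_{L_p(\alpha)}$, this shows that (1) and (2)
need only be checked for $u\in X_p$.

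\begin{lemma}\label{reduce}
Suppose that a completed frame satisfies Definition \ref{poset}(1), and let
$N$ be a model. Assume that $\xi\in N$ is least such that some $u$ fails to
respect $N$ at $\xi$, and let $\eta:=C_\xi(\ell(u))$. Then $u^\eta$ also
fails to respect $N$ at $\xi$. If $N$ is uncountable, there is no such
$\xi$.
\end{lemma}

\begin{proof}
Let $\epsilon:=N(\ell(u))$, so $\ell(u)<\epsilon<\xi$. If
$\eta\ge\epsilon$, then $\eta=C_\xi(\epsilon)\in N$, and by minimality
$(u^\epsilon)^\xi=((u^\epsilon)^\eta)^\xi=(u^\eta)^\xi=u^\xi$, which is
false. So $\eta<\epsilon$. By Lemma \ref{elem}(1),
$C_\epsilon=C_\xi\cap\epsilon$. Hence $u^\epsilon=(u^\eta)^\epsilon$ and
$u^\xi=(u^\eta)^\xi$, and $N(\eta)=\epsilon$. If $N$ is uncountable, then
$N\cap\kappa$ is an ordinal, so Lemma \ref{elem}(1) gives
$N(\eta)\in\{\eta,\xi\}$, a contradiction.
\end{proof}

\begin{lemma}\label{extend}
\begin{enumerate}
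\item For any precondition $q$ and finite $a\subseteq\lambda$, there is a
condition $q'$ with $a\subseteq L_{q'}$ which has the same side condition
and the same completed frame as $q$. If $q\le p$, then $q'\le p$.
\item Let $p\in\p$, $t\in X_p\cup\{\infty\}$, and let $y\notin X_p$ be a
point with $\ell(y)\in L_p\cap\ell(t)$. Then there is $q\le p$ in which $y$
has the same type over $X_p$ as $t$.
\item If $M$ is a model and $p\in M\cap\p$, then some $q\le p$ is ready for
$M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Enlarge $L_q$ using Lemma \ref{finite} with $h(\xi)\supseteq D^q_\xi$,
and restrict the completion to the new set of levels. A new point $o_\alpha$
has the type of $o_{L_q(\alpha)}$ over $X_q$.

(2) Choose new points $y_\beta$ of level $\beta$ for
$\beta\in L_p\cap[\ell(y),\ell(t))$, the lowest being $y$. Let
$y_\beta^\xi:=y_\xi$ for $\xi\in L_p\cap[\beta,\ell(t))$, and
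$y_\beta^\xi:=t^\xi$ for $\xi\ge\ell(t)$. Now use $(*)$.

(3) We may assume that $\tau:=\sup(M\cap\kappa)<\kappa$. Add the flag
$(B(\sup(M),\tau),\tau)$, which covers $M\cap\lambda$ by Lemma
\ref{limit}(1). If $M$ is countable, also add $M$ to $A_p$, and add the
flags $(H_M,\sup(M\cap j))$ for $(H,j)\in\h_p$. Note that $H^M=H$. The
first new flag has no traces on the countable models involved. By Lemma
\ref{trace}(3), the traces of the others are covered by the traces of the
corresponding $(H,j)$. So we have a side condition.

Keep the frame of $p$. Its points respect $M$, as $L_p\subseteq M$. For
$\xi\in L_p$, a new member $\alpha$ of $D_\xi$ has the form
$\sup(M\cap\alpha')$ with $\alpha'\in D^p_\xi\cup\{\xi\}$. Then
$L_p(\alpha)=\alpha'$, which gives both (3) and (c) of Definition
\ref{poset}. Finally apply (1).
\end{proof}

\section{A PCF space on $\omega_3+1$}

In this section we assume the following amalgamation property, whose proof
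occupies Sections 6--8.

\begin{proposition}\label{amalg}
Let $M'\prec H(\chi)$ be such that $\p\in M'$ and $M:=M'\cap H(\lambda)$ is
a model. Let $\Phi\in M'$ be a set of pairs $(p,z)$ with $p\in\p$ and
$z\in X_p$, closed under extending $p$. Suppose that $(q,y)\in\Phi$, $q$ is
ready for $M$, and $M(\ell(y))\in L_q\cup\{\lambda\}$. Then there are
$(p,z)\in\Phi\cap M'$ and $s\le p,q$ such that in $s$, the point $z$ has the
same type over $X_q$ as $y^{M(\ell(y))}$.
\end{proposition}

\begin{corollary}
The poset $\p$ preserves all cardinals and cofinalities.
\end{corollary}

\begin{proof}
Readiness passes to extensions. Letting $\Phi$ come from a dense open set in
$M'$, we see that any condition ready for $M$ is $M'$-generic. By Lemmas
\ref{exist} and \ref{extend}(3), $\p$ preserves $\omega_1$ and $\kappa$.
Every condition is ready for every model of size $\kappa$, so $\p$ is
$\lambda$-c.c.
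\end{proof}

\begin{definition}
For $\eta>0$, an \emph{$\eta$-space} is a compact Hausdorff scattered space
satisfying (P3), whose $\alpha$-th Cantor--Bendixson level is countably
infinite for $\alpha<\eta$ and a singleton for $\alpha=\eta$, together with
a point $o_\alpha$ in each level, such that the following holds. For each
$\xi\le\eta$ of uncountable cofinality there is a club $D\subseteq\xi$ such
that the closure of $\{o_\alpha:\alpha\in D\}$ contains no point of level at
least $\xi$ other than $o_\xi$.
\end{definition}

An $\eta$-space yields a PCF space on $\omega\cdot\eta+1$. Namely, enumerate
level $\alpha$ by $[\omega\cdot\alpha,\omega\cdot\alpha+\omega)$, beginning
with $o_\alpha$. Then (P1) and (P4) are clear, and (P2) holds because every
point of a higher level is a limit of level $\alpha$.

Let $G$ be generic for $\p$. By Lemma \ref{extend}, $G$ determines $u^\xi$
for all points $u$ and all $\xi\ge\ell(u)$. For $t\in\lambda\times\omega$,
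let $U_t:=\{u:\ell(u)\le\ell(t),\ u^{\ell(t)}=t\}$. Give
$X:=(\lambda\times\omega)\cup\{\infty\}$ the topology generated by the sets
$U_t$ and their complements.

\begin{thm}\label{space}
In $V[G]$, $X$ is a $\lambda$-space whose $\alpha$-th level is
$X_\alpha:=\{\alpha\}\times\omega$ for $\alpha<\lambda$. Moreover, the sets
$U_t$ for $t\in X_\alpha$ partition $\bigcup_{\beta\le\alpha}X_\beta$ into
compact open sets.
\end{thm}

\begin{proof}
The space is clearly Hausdorff. For $p\in G$ and $t\in X_p\cup\{\infty\}$,
let $W_p(t)$ be the set of points with the same type over $X_p$ as $t$.
These sets form a neighborhood base at $t$. By Definition \ref{poset}(b),
for $t\in X_p$,
$$
W_p(t)=U_t\setminus\bigcup\{U_x:x\in X_p,\ \ell(x)<\ell(t)\}.
$$
So an ultrafilter on $X$ converges to a point $t$ of least level such that
$U_t$ is in the ultrafilter, or to $\infty$ if there is no such $t$. Hence
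$X$ is compact. All points of $U_t$ other than $t$ have lower level. By Lemma
\ref{extend}(2) and density, every neighborhood of any $t\in X$ meets every
lower level. This identifies the Cantor--Bendixson levels, and the statement
about partitions is clear.

Let $\xi<\lambda$ have uncountable cofinality, and let
$D_\xi:=\bigcup_{p\in G}D^p_\xi$. By Lemma \ref{extend}(3), applied to
countable models, $D_\xi$ is cofinal in $\xi$. Suppose that
$\alpha\in\xi\setminus D_\xi$, and take $p\in G$ with
$\alpha,\xi\in L_p$. By Definition \ref{poset}(c), $D_\xi$ misses
$[\sup(L_p\cap\alpha),\alpha]$. So $D_\xi$ is closed. And
$\{o_\alpha:\alpha\in D_\xi\}$ is contained in the closed set $U_{o_\xi}$.

For (P3), it suffices to show that any $Y\subseteq X$ which contains the
closures of its countable subsets is closed. Suppose that $p_0$ forces that
$\dot Y$ is such a set and $t$ is in its closure but not in it. Choose a
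countable $M'$ as in Proposition \ref{amalg} containing $p_0$, $t$, and
$\dot Y$, and let $q_0\le p_0$ be ready for $M$. We show that $q_0$ forces
that $t$ is in the closure of $\dot Y\cap M$, which is a contradiction.

Let $q_1\le q_0$, with $t\in X_{q_1}\cup\{\infty\}$, and work below $q_1$.
The points having the same type as $t$ over $M\cap(\lambda\times\omega)$
form the intersection of a decreasing sequence of clopen neighborhoods of
$t$. Choose a point of $Y$ in each of them. A cluster point $y$ of this
sequence lies in $Y$ and in the intersection. So $y\ne t$, hence
$y\ne\infty$, and comparing the lowest elements of the two types gives
$y^{M(\ell(y))}=t$. Fix $q\le q_1$ forcing this for a particular
$y\in X_q$, with $M(\ell(y))\in L_q\cup\{\lambda\}$. Apply Proposition
\ref{amalg} to $\Phi:=\{(p,z):z\in X_p,\ p\Vdash z\in\dot Y\}$. We obtain
$s\le q_1$ forcing that $W_{q_1}(t)$ meets $\dot Y\cap M$. By density, we
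are done.
\end{proof}

\section{Reflection}

Fix $M'$, $M$, $\Phi$, $q$, and $y$ as in Proposition \ref{amalg}. By Lemma
\ref{finite} and the proof of Lemma \ref{extend}(1), we may extend $q$ so
that $L_q$ contains $\kappa$ and all indices of flags in $\h_q$, and
$$
N(\alpha),\ \sup(N\cap\alpha),\ \sup(H\cap\alpha),\ \sup(H\cap N)\
\in\ L_q\cup\{\lambda\}
$$
whenever $\alpha\in L_q\cup\{\lambda\}$, $N\in A_q\cup\{M\}$, and
$(H,j)\in\h_q$.

\begin{notation}
Let $R:=(L_q\cap M)\cup\{\lambda\}$. Call $\mu\in R$ a \emph{gap} if
$\delta_\mu:=\sup(M\cap\mu)$ is less than $\mu$.
\end{notation}

For a gap $\mu$, the ordinal $\delta_\mu$ is in $L_q\setminus M$ and is a
limit point of $M$. Every $\alpha\in L_q\setminus R$ lies in
$[\delta_\mu,\mu)$, where $\mu=R(\alpha)=M(\alpha)$ is a gap. For each gap
$\mu$, choose $\beta_\mu\in M\cap\lim(C_{\delta_\mu})$ large enough that,
letting $I_\mu:=(\beta_\mu,\delta_\mu)$:
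\begin{enumerate}
\item[(B1)] $L_q\cap\delta_\mu\subseteq\beta_\mu$, and any $N\in A_q$, any
$C_\xi$ with $\xi\in L_q$, and any $H$ with $(H,j)\in\h_q$ is either cofinal
in $\delta_\mu$ or misses $[\beta_\mu,\delta_\mu)$;
\item[(B2)] if $\mu\le\kappa$, then $\ot(C_\xi\cap\alpha)\notin I_\mu$ for
all $\alpha,\xi\in L_q$;
\item[(B3)] if $\mu\le\kappa$, $\eta\in L_q$, and $k\in I_\mu$, then
$B(\eta,k)\cap T_k\subseteq T_{\delta_\mu}$.
\end{enumerate}
To arrange (B3), suppose that $\xi_0$ is the least member of
$B(\eta,\delta_\mu)\setminus T_{\delta_\mu}$. Take $\beta_\mu$ above
$\rho(\xi_0,\eta)$ and above the bounded set $E_{\xi_0}\cap\delta_\mu$. Then
$B(\eta,k)\cap T_k\subseteq\xi_0$ for all $k\in I_\mu$.

Let $I$ be the union of the intervals $I_\mu$. Say that $N\in A_q$ is
\emph{active at $\mu$} if it is cofinal in $\delta_\mu$. The next lemma is
immediate from (B1), coherence, and Lemmas \ref{balls} and \ref{compare}(2).

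\begin{lemma}\label{active}
Let $\mu$ be a gap.
\begin{enumerate}
\item If $N$ is active at $\mu$, then $M\le N$,
$M\cap C_{\delta_\mu}\subseteq N$, and $M\cap N$ is cofinal in
$\delta_\mu$. In particular $\beta_\mu\in N$. If $\mu\le\kappa$ or
$\mu=\lambda$, then $M\cap\delta_\mu\subseteq N$.
\item If $\xi\in L_q$ and $C_\xi$ meets $I_\mu$, then
$C_\xi\cap\delta_\mu=C_{\delta_\mu}$. If $\mu<\lambda$, then
$C_{\delta_\mu}=C_\mu\cap\delta_\mu$.
\item If $(H,j)\in\h_q$ and $H$ meets $I_\mu$, then
$H\cap\delta_\mu=B(\delta_\mu,j)\supseteq\lim(C_{\delta_\mu})$. So
$\beta_\mu\in H$, and $c_\gamma(j)\in I_\mu$ for any $\gamma\in H\cap I_\mu$
of cofinality $\kappa$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{reflect}
There are $(p,z)\in\Phi\cap M'$ and an increasing bijection
$\sigma:L_q\to L_p$, extended by $\sigma(\lambda)=\lambda$, such that:
\begin{enumerate}
\item $\sigma$ fixes $R$ and maps $L_q\cap[\delta_\mu,\mu)$ into $I_\mu$;
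\item $(\alpha,n)\mapsto(\sigma(\alpha),n)$ is an isomorphism of frames
taking $y$ to $z$, and $\sigma[D^q_\xi]=D^p_{\sigma(\xi)}$ for $\xi\in L_q$;
\item for each $(H,j)\in\h_p$ there is $(H^*,j^*)\in\h_q$ with
$j=\sigma(j^*)$, such that
$\sup(H\cap\sigma(\alpha))=\sigma(\sup(H^*\cap\alpha))$ for all
$\alpha\in L_q\cup\{\lambda\}$, and $\beta_\mu\in H$ iff
$\beta_\mu\in H^*$;
\item $\Delta_q(j)\cap M\subseteq\Delta_p(j)$ for $j\in R\cap\kappa$;
\item $K\cap N\cap\lambda\subseteq\Delta_p(\sup(K\cap N\cap\kappa))$ for all
$K\in A_p$ and $N\in A_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We list finitely many properties of $(q,y)$ with parameters in $M'$ and use
elementarity. For (1)--(3), the parameters are $R$, the ordinals
$\beta_\mu$, and a finite isomorphism type. We require that
$\beta_\mu<\sigma(\alpha)<\mu$, which for $\sigma(\alpha)\in M$ gives (1).
For (4), reflect the statements $H^M\subseteq\Delta_q(j)$ for
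$(H,j)\in\h_q$ with $j\in R$.

For each $N\in A_q$ with $M\not\le N$, reflect Lemma \ref{ready}(3), whose
parameter $N\cap M\cap\lambda$ is in $M$ by Lemma \ref{compare}(3). As each
$K\in A_p$ is a subset of $M$, this gives (5) for such $N$. Now suppose that
$M\le N$, and let $\nu:=M(\sup(M\cap N\cap\kappa))$. Then
$K\cap N\cap\kappa=K\cap\nu$. If $\nu=\kappa$, (5) holds by Definition
\ref{side}(2) for $K$. Otherwise
$M\cap N\cap\lambda\subseteq\Delta_p(\nu)$ by Lemma \ref{ready}(2) and (4),
and we apply Lemma \ref{ready}(2) to $K$ in $p$.
\end{proof}

Fix such $p$, $z$, and $\sigma$. We will construct a precondition $s$ below
$p$ and $q$.

\section{Amalgamation of side conditions}

Let $A_s:=A_p\cup A_q$, and let $\h_s$ be the closure of $\h_p\cup\h_q$
under $N$-traces for $N\in A_s$. By Lemmas \ref{finflags} and
\ref{reflect}(5), this is a side condition. We must show that the new flags
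make no promises which $p$ or $q$ has ruled out.

\begin{definition}
A flag $(H,k)$ is \emph{safe} if $k\in L_q\cup I$ and, letting $j:=M(k)$:
\begin{enumerate}
\item[(S1)] if $\eta\notin I$ is a top of $H$, then
$H\cap\eta\subseteq\Delta_q(L_q(k))$;
\item[(S2)] if $\xi\in H\cap I$, then $\rho(\xi,M(\xi))<k$;
\item[(S3)] if $j<\kappa$ and $\xi\in H\cap M$, then $\xi\in\Delta_p(j)$, and
moreover either $k=j$, or $\xi\in\Delta_q(j)$, or $k=\sup(N\cap j)$ for some
$N\in A_q$ containing $\xi$ and $j$;
\item[(S4)] if $k\in I$, $\xi\in H$ has cofinality $\kappa$, and
$c_\xi(j)\in M$, then $\xi\in M$.
\end{enumerate}
\end{definition}

An initial segment of a safe flag, with the same index, is safe.

\begin{lemma}\label{base}
All flags in $\h_p\cup\h_q$ are safe.
\end{lemma}

\begin{proof}
Let $(H,k)\in\h_q$. (S1) is trivial and (S4) is vacuous. (S3) follows from
Lemmas \ref{ready}(2) and \ref{reflect}(4). If $\xi\in H\cap I_\mu$, then by
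Lemma \ref{active}(3) there is $\gamma\in H\cap M$ above $\xi$, and (S2)
follows from Lemma \ref{elem}(2).

Now let $(H,k)\in\h_p$, so $H$ and $k=j$ are in $M$. Then (S3) is trivial
and (S2) follows from Lemma \ref{elem}(2). In (S4), $\xi=H(c_\xi(j))\in M$
by Lemma \ref{balls}(4).

For (S1), take $(H^*,j^*)$ as in Lemma \ref{reflect}(3). Either
$j=j^*=L_q(j)$, or $j\in I_{\nu}$, where $\nu=M(j^*)$ and
$L_q(j)=\delta_\nu=\sup(M\cap j^*)$. In both cases
$H^*\cap M\subseteq\Delta_q(L_q(j))$. Let $\eta\notin I$ be a top of $H$ and
$\eta':=L_p(\eta)$. Since $\sup(H\cap\eta')\in L_p\cap[\eta,\eta']$, $\eta'$
is also a top of $H$.

Suppose that $\eta'\in R$. Then $\eta'$ is a top of $H^*$, so
$B(\eta',j^*)\subseteq H^*$ and $H\cap\eta'=B(\eta',j)$. If $j=j^*$ we are
done. If $\nu=\kappa$, then $\eta'\in M\cap\lambda\subseteq
\Delta_q(\delta_\kappa)$, which suffices. Otherwise
$B(\eta',j)\subseteq T_{\delta_\nu}$ by (B3), and so
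$B(\eta',j)\subseteq(H^*)_M\subseteq\Delta_q(\delta_\nu)$ by Lemma
\ref{trace}(2).

Suppose that $\eta'\in I_\mu$. Then $\eta\le\beta_\mu$ and
$\eta'=\sigma(\delta_\mu)$. So $\delta_\mu$ is a top of $H^*$, and hence
$\beta_\mu$ is in $H^*$ and in $H$. Thus $\beta_\mu\in\Delta_q(L_q(j))$ and
$H\cap\eta\subseteq B(\beta_\mu,j)\subseteq\Delta_q(L_q(j))$.
\end{proof}

\begin{lemma}\label{Kops}
If $K\in A_p$, then the $K$-traces of a safe flag are safe.
\end{lemma}

\begin{proof}
Let $(H,k)$ be safe with $K(k)<\kappa$, and let $j:=M(k)$. Since
$K\subseteq M$, we have $K(k)=K(j)$. By (S3), $H\cap K\subseteq G$ for some
$(G,j)\in\h_p$. By Lemma \ref{trace}(3), each $K$-trace of $(H,k)$ is an
initial segment of a flag in $\h_p$.
\end{proof}

\begin{lemma}\label{Nops}
If $N\in A_q$, then the $N$-traces of a safe flag are safe.
\end{lemma}

\begin{proof}
Let $(H',k')$ be an $N$-trace of a safe flag $(H,k)$. Write
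$\eta_0:=\sup(H\cap N)$ and $\eta_1:=N(\eta_0)$, so
$H'\subseteq B(\eta_1,k')$. If $k\in I_\nu$ and $N$ is active at $\nu$, then
$k'\in I_\nu$. Otherwise $N(k)=N(L_q(k))$ and $k'\in L_q$.

\medskip
\noindent\emph{Claim 1:} If $\eta_0\notin I$, then
$H'\subseteq\Delta_q(L_q(k'))$.
\medskip

By (S1), $H\cap N\subseteq G$ for some $(G,L_q(k))\in\h_q$. If
$k'\in L_q$, apply Lemma \ref{trace}(3). So assume that $k\in I_\nu$ and $N$
is active at $\nu$. Then $L_q(k')=L_q(k)=\delta_\nu=\sup(N\cap\delta_\nu)$.
If $N(\delta_\nu)=\kappa$, then
$\eta_1\in N\cap\lambda\subseteq\Delta_q(\delta_\nu)$, and we are done.
Otherwise let $\eta_2:=N(\sup(G\cap N))$. Then $\eta_2\in L_q$ and
$\eta_1\le\eta_2$. If $\eta_1=\eta_2$, then by (B3),
$$
H'\subseteq B(\eta_2,k')\cap T_{k'}\subseteq G_N\subseteq
\Delta_q(\delta_\nu).
$$
If $\eta_1<\eta_2$, there is $\gamma\in G\cap N$ with $\gamma\ge\eta_1$, and
Lemma \ref{elem}(3) gives
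$H'\subseteq H^N\subseteq B(\gamma,\delta_\nu)\subseteq G$.

\medskip
\noindent\emph{Claim 2:} If $\eta_0\in I_\mu$, then $N$ is active at $\mu$,
$\eta_1\in I_\mu$, and $H'\subseteq B(\gamma,k')$ for some
$\gamma\in M\cap N$.
\medskip

The first two assertions follow from (B1). Let $Z:=M\cap N$ and
$\gamma:=Z(\eta_0)$. By elementarity and Lemma \ref{elem}(3), it suffices to
show that $H\cap N\subseteq B(\gamma,k)$. If $\eta_0$ is a top of $Z$, then
$\eta_0\in\lim(C_\gamma)\cup\{\gamma\}$, and this is clear. Otherwise all
sufficiently large $\xi\in H\cap N$ lie in $I_\mu\setminus M$ and satisfy
$Z(\xi)=\gamma$. The walk from $\gamma$ to such a $\xi$ lies in $N$. Let
$\gamma'\in Z$ be the last ordinal on it before it first leaves $M$. By Lemma
\ref{elem} and (S2),
$$
\rho(\xi,\gamma)\le\rho(\xi,\gamma')=\rho(\xi,M(\xi))<k.
$$
By subadditivity the claim follows.

\medskip
In proving (S1) and (S2), we use Lemma \ref{trace}(4) to replace $H$ by an
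initial segment, redefining $\eta_0$ and $\eta_1$ accordingly.

(S1) Let $\eta\notin I$ be a top of $H'$, and replace $H$ by
$H\cap N(\eta)$. Then $\eta_0\le\eta\le\eta_1$. So $\eta_0\notin I$ by Claim
2, and Claim 1 applies.

(S2) Let $\xi\in H'\cap I_\mu$, and replace $H$ by $H\cap N(\xi+1)$. Then
$\eta_1=N(\xi+1)$. If $N$ is active at $\mu$, then $\eta_0\in I_\mu$ because
$\beta_\mu\in N$, and we apply Claim 2 and Lemma \ref{elem}(2). If not, then
$\eta_1=N(\delta_\mu)\in L_q$. By Lemma \ref{active}(2), the walk from
$\eta_1$ to $\xi$ stays in $L_q$ until it reaches some $\gamma$ with
$C_\gamma\cap\delta_\mu=C_{\delta_\mu}$. So by Lemmas \ref{limit}(1) and
\ref{elem}(2),
$\rho(\xi,M(\xi))\le\rho(\xi,\delta_\mu)\le\rho(\xi,\eta_1)<k'$.

For (S3) and (S4), return to the original $H$, and let $j:=M(k)$.

\medskip
\noindent\emph{Case 1:} $M\le N$ and $j\in N\cap\kappa$. Then
$M\cap j\subseteq N$, so $M(k')=j$. Let $\xi\in H'$, and suppose that either
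$\xi\in M$, or $\cf(\xi)=\kappa$ and $c_\xi(j)\in M$. We claim that
$\xi\in N$. In both cases $B:=B(\xi,j)$ and the restriction of
$\rho(\cdot,\xi)$ to $B$ are in $M$. For $\xi'\in B\cap M$ we have
$\rho(\xi',\xi)\in M\cap j\subseteq k'$. So $k'\in E_{\xi'}$, and therefore
$j=M(k')\in E_{\xi'}$. By elementarity $B\subseteq T_j$. Hence $\ot(B)$ is a
member of $M$ which is at most $b(j)\in M\cap N\cap\kappa$, so
$\ot(B)\in N$. As $\xi$ is the $\ot(B)$-th element of $B(\eta_1,j)\in N$,
the claim holds.

Thus $\xi\in H^N\cap N\subseteq H$. Since $k'\in I$ implies $k\in I$,
property (S4) and the first part of (S3) are inherited from $(H,k)$. For the
second part of (S3), we may assume that $\xi\notin\Delta_q(j)$. Then either
$k=j$, or $\cf(j)=\omega_1$ and $k$ is the $(N_1\cap\omega_1)$-th element of
$F_j$ for some $N_1\in A_q$. In both cases $k'$ is one of $k$, $j$, and
$\sup(N\cap j)$, and each of these is allowed.

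\medskip
\noindent\emph{Case 2:} Otherwise. By Lemma \ref{active}(1), $k'\in L_q$, so
(S4) is vacuous. Assume that $j':=M(k')<\kappa$. By Lemma \ref{reflect}(4),
it suffices to show that $H'\cap M\subseteq\Delta_q(j')$. If
$\eta_0\notin I$, this follows from Claim 1 and Lemma \ref{ready}(2). If
$\eta_0\in I$, then $M\le N$, so by the case assumption $k$ and $k'$ are at
least $\sup(M\cap N\cap\kappa)$. By Lemma \ref{remainder}(1), the ordinal
$\gamma$ of Claim 2 is in $\Delta_q(j')$. So
$H'\subseteq B(\gamma,j')\subseteq\Delta_q(j')$.
\end{proof}

\begin{proposition}\label{promise}
Let $\xi\in L_p\cup L_q$ and $\alpha\in D^s_\xi$.
\begin{enumerate}
\item If $\xi\in L_q$, then $L_q(\alpha)\in D^q_\xi$.
\item If $\xi\in L_p$, then $M(\alpha)\in D^p_\xi\cup\{\xi\}$.
\item One of the following holds:
\begin{enumerate}
\item[(i)] $\xi\in L_q$ and $I\cap[\alpha,L_q(\alpha))=\emptyset$;
\item[(ii)] $\xi\in L_p$, and $\alpha\in M$ or $M(\alpha)\notin R$;
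\item[(iii)] $\xi\in L_p$, $M(\alpha)\in R$, and
$\alpha\in D^q_{M(\alpha)}$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
First let $\cf(\xi)=\omega_1$ and $\alpha=\sup(N\cap\xi)$, where
$\xi\in N\in A_s$. Suppose that $N\in A_p$. Then $\xi\in L_p$, and (2) and
(ii) hold. If $\xi\in R$, then $\alpha=\sigma(\alpha^*)$ for some
$\alpha^*\in D^q_\xi\subseteq F_\xi$. Either $\alpha^*=\alpha$, or else $M$
is countable and $\alpha^*\ge\delta_\xi$, so that
$L_q(\alpha)=\delta_\xi\in D^q_\xi$. This proves (1). Suppose that
$N\in A_q$. If $\xi\in L_q$, then (1) and (i) hold. Assume that
$\xi\in L_p$. If $M\le N$, then $M(\alpha)=\xi$, which gives (2), and also
(ii) when $\xi\notin L_q$. If $M\not\le N$, then $N$ is nowhere active. So
$\xi\in R$ and $\alpha\in M$, and (2) follows from Lemma \ref{reflect}(2).

Now let $\cf(\xi)=\kappa$ and $\alpha=c_\xi(k)$, where $\xi\in H$ and
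$(H,k)\in\h_s$. This flag is safe by Lemmas \ref{base}--\ref{Nops}. Let
$j:=M(k)$. Statement (2) follows from (S3), since $M(\alpha)=c_\xi(j)$. If
$\xi\in L_q$, then $\xi+1\notin I$, so $\xi\in\Delta_q(L_q(k))$ by (S1). By
(B2), $L_q(\alpha)=c_\xi(L_q(k))$. This proves (1), and also (i) when
$k\in L_q$.

Suppose that $\xi\in L_q\setminus M$ and $k\in I_\nu$. If (i) fails, then
$c_\xi(\delta_\nu)=\delta_\mu$ for some gap $\mu$. Since
$j\in M\cap\delta_\nu$, Lemma \ref{limit}(2) gives $c_\xi(j)\in M$,
contradicting (S4).

Finally suppose that $\xi\in L_p$ and (ii) fails, so $k\ne j$ and
$c_\xi(j)\in R$. If $j=\kappa$, then $\xi\in R$. If $\xi\in\Delta_q(j)$,
then $j\in R$, and $\xi\in R$ by Lemma \ref{active}(3). In both cases
$k\notin I$, so (i) holds. By (S3), the only other possibility is that
$k=\sup(N\cap j)$ with $\xi,j\in N\in A_q$. Then
$\alpha=\sup(N\cap c_\xi(j))$, and (iii) holds.
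\end{proof}

\section{Amalgamation of frames}

The frame of $s$ needs some levels besides those of $p$ and $q$. Fix
$\eta^*\in M\cap C_{\delta_\lambda}$ above $\beta_\lambda$ and above $L_p$.
Let
$$
L^*:=\{c_\gamma(\zeta):\gamma\in L_p\setminus R,\ \cf(\gamma)=\kappa,\
\zeta\notin M,\ \gamma\in\Delta_q(\zeta)\},
$$
and let $L:=L_p\cup L_q\cup L^*\cup\{\eta^*\}$. Note that
$L\setminus L_q\subseteq I$ by the next lemma.

\begin{lemma}\label{Lstar}
Let $\epsilon=c_\gamma(\zeta)$ be as in the definition of $L^*$, with
$\gamma\in I_\mu$.
\begin{enumerate}
\item $\epsilon\in I_\mu\setminus M$, and $\epsilon$ determines $\gamma$. We
write $\gamma=\gamma(\epsilon)$.
\item $M(\epsilon)\in D^p_\gamma\cup\{\gamma\}$ and
$\epsilon\in C_{M(\epsilon)}$.
\item If $N\in A_q$ meets $[\epsilon,\gamma]$, then $\gamma\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas \ref{active}(3) and \ref{balls}(4), $\epsilon\in I_\mu$ and
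$\gamma$ is the least member of $B(\delta_\mu,\zeta)\setminus\epsilon$. Since
$\zeta=\ot(C_\epsilon)$, (1) follows. (2) follows from Proposition
\ref{promise}(2) and Lemma \ref{elem}(1). For (3), let
$\alpha\in N\cap[\epsilon,\gamma]$. As $N$ is active at $\mu$, there is
$\gamma'\in N\cap\lim(C_{\delta_\mu})$ above $\gamma$, and
$\gamma=B(\gamma',\zeta)(\alpha)$. The function
$k\mapsto B(\gamma',k)(\alpha)$ is definable in $N$ and nonincreasing. So its
range is finite, and its values below $\lambda$ are in $N$.
\end{proof}

\begin{lemma}\label{newlevel}
Suppose that $N\in A_q$, $\gamma\in(L_p\setminus R)\cap N$, and
$j\in(M\cap\ot(C_\gamma))\setminus N$. Then $\epsilon:=N(c_\gamma(j))$ either
equals $\gamma$, or is in $L^*$ with $\gamma(\epsilon)=\gamma$.
\end{lemma}

\begin{proof}
The model $N$ is active at $R(\gamma)$, so $M\le N$. By Lemma
\ref{compare}(1), $j\ge\sup(M\cap N\cap\kappa)$, and so
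$\ot(C_\gamma)=\kappa$. We have $\epsilon=c_\gamma(N(j))$. If
$N(j)<\kappa$, then $N(j)\notin M$, and $\gamma\in\Delta_q(N(j))$ by Lemma
\ref{remainder}(2).
\end{proof}

Call a pair $\alpha<\xi$ of members of $L$ \emph{exceptional} if
$\alpha\in I_\lambda$ and $\xi\ge\delta_\lambda$, or if $\xi=\eta^*$.

\begin{lemma}\label{closed}
Let $\alpha<\xi$ in $L$ be nonexceptional. Then $C_\xi(\alpha)\in L$, and
$N(\alpha)\in L$ whenever $\xi\in N\in A_s$.
\end{lemma}

\begin{proof}
If $\xi\in L^*$, then $C_\xi=C_{\gamma(\xi)}\cap\xi$, so we may replace $\xi$
by $\gamma(\xi)\in L_p$. If $\xi\in L_q$ and $\alpha\in I_\mu$, then
$\mu<\lambda$ and $C_\xi(\alpha)$ is $L_q$-valued or equals $C_\mu(\alpha)$,
by Lemma \ref{active}(2). So the only case to consider is that $\xi\in L_p$
and $\alpha\notin M$. Let $\alpha':=M(\alpha)\in L_p$. By Lemma
\ref{elem}(1), $C_\xi(\alpha)$ is $C_\xi(\alpha')\in L_p$ or
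$C_{\alpha'}(\alpha)$. The latter is in $L_q$ if $\alpha\in L_q$, and equals
$\alpha$ if $\alpha\in L^*$.

If $N\in A_p$, then $N(\alpha)=N(M(\alpha))\in L_p$. Let $N\in A_q$. We may
assume that $\alpha\in I_\mu\setminus N$ and that $N$ is active at $\mu$,
since otherwise $N(\alpha)$ is $\alpha$ or is in $L_q$. Suppose that
$\alpha\in L_p$. Then $\mu<\lambda$ by Lemma \ref{active}(1). The walk from
$\mu$ to $\alpha$ lies in $L_p$, and its second term is in
$M\cap C_{\delta_\mu}\subseteq N$. Continue along it to the first step from
some $\gamma\in N\cap I_\mu$ to some $c_\gamma(j)\notin N$. Then
$N(\alpha)=N(c_\gamma(j))\in L$ by Lemmas \ref{elem}(1) and \ref{newlevel}.

Suppose that $\alpha=c_\gamma(\zeta)\in L^*$. If $\gamma\notin N$, then
$N(\alpha)=N(\gamma)$ by Lemma \ref{Lstar}(3), and the previous case applies.
If $\gamma\in N$, then $N(\alpha)=c_\gamma(N(\zeta))$, where
$N(\zeta)=\kappa$ or $\gamma\in\Delta_q(N(\zeta))$. So $N(\alpha)$ is in
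$L^*$, or is in $L_p$ by Proposition \ref{promise}(2).
\end{proof}

The frames of $p$ and $q$ agree on the levels in $R$. For
$u\in X_p\cup X_q$, let $\bar u:=u^{R(\ell(u))}$, a point of
$(X_p\cap X_q)\cup\{\infty\}$. The points of $q$ respect $M$, by Definition
\ref{poset}(2) or Lemma \ref{reduce}. So in $q$, and by isomorphism in $p$,
we have $u^\xi=\bar u^\xi$ for all $\xi\in R\setminus\ell(u)$.

\begin{definition}
For $x\in X_p\cup\{\infty\}$ and $\alpha\in L$ with
$\alpha<\ell(x)\le R(\alpha)$, where $\alpha\ge\eta^*$ if $x=\infty$, choose
a new point $[x]_\alpha$ of level $\alpha$, called a \emph{shadow} of $x$.
Choose them distinct, and so that
$$
[o_{M(\epsilon)}]_\epsilon=o_\epsilon\text{ for }\epsilon\in L^*,\qquad
[\infty]_{\eta^*}=o_{\eta^*}.
$$
Let $X_s$ consist of $X_p$, $X_q$, and the shadows, so $L_s=L$. Keep the
values of $p$ and $q$, and for $\xi\in L$ define the others as follows.
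\begin{enumerate}
\item Let $u\in X_p$. If $\xi\in L^*$ and $x:=u^{\gamma(\xi)}$, then
$u^\xi:=o_\xi$ when $x=o_{\gamma(\xi)}$, and $u^\xi:=[x]_\xi$ otherwise. Let
$u^{\eta^*}:=o_{\eta^*}$. If $\xi\in L_q\setminus R$, then
$u^\xi:=[\bar u]_\xi$ when $\xi<\ell(\bar u)$, and $u^\xi:=\bar u^\xi$
otherwise.
\item If $u\in X_q$ and $\xi\notin L_q$, then $u^\xi:=\bar u^\xi$.
\item $[x]_\alpha^\xi:=[x]_\xi$ if $\xi<\ell(x)$, and
$[x]_\alpha^\xi:=x^\xi$ otherwise.
\end{enumerate}
\end{definition}

We record three consequences.
\begin{enumerate}
\item[(V1)] The values of $u\in X_p$ at levels in $L_q$ depend only on
$\bar u$.
\item[(V2)] The values of $u\in X_q$ at levels in $R\cup(L\setminus L_q)$
are those of $\bar u$.
\item[(V3)] If $\xi\in L^*$, $\gamma=\gamma(\xi)$, and $\alpha<\xi$ is in
$D^s_\gamma\cap(L_p\cup L^*)$, then $o_\alpha^\xi=o_\xi$ and
$o_\alpha^\gamma=o_\gamma$.
\end{enumerate}
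For (V3), $o_\alpha$ is $o_{M(\alpha)}$ or a shadow of it, and
$o_{M(\alpha)}^\gamma=o_\gamma$ by Proposition \ref{promise}(2). If
$M(\alpha)<\xi$, then $o_\alpha^\xi=o_\xi$ by (1). Otherwise
$M(\xi)=M(\alpha)$, and it holds by (3).

\begin{proposition}
The frame and side condition of $s$ form a precondition.
\end{proposition}

\begin{proof}
We verify Definition \ref{poset}(1)--(3) for $\xi\in L$. All points below
level $\eta^*$ have the value $o_{\eta^*}$ there, so assume that
$\xi\ne\eta^*$.

\medskip
\noindent\emph{Requirement (3).} Let $\alpha\in D^s_\xi$. Suppose that
$\xi\in L_p\cup L_q$, and apply Proposition \ref{promise}. In case (i),
$L(\alpha)=L_q(\alpha)\in D^q_\xi$. In case (ii), $o_{L(\alpha)}$ is
$o_{M(\alpha)}$ or a shadow of it, since every level in
$L\cap[\alpha,M(\alpha))$ is in $L^*$. In case (iii),
$\overline{o_\alpha}=o_{M(\alpha)}$, and we use (V2). In all cases
$o_\alpha^\xi=o_\xi$.

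Suppose that $\xi=c_\gamma(\zeta)\in L^*$. Then $\cf(\xi)=\omega_1$ and
$\alpha=\sup(N\cap\xi)$ with $\xi\in N\in A_q$. By Lemma \ref{Lstar}(3),
$\gamma\in N$, and $\alpha=c_\gamma(\sup(N\cap\zeta))$. By Lemma
\ref{ready}(2), $\gamma\in\Delta_q(\sup(N\cap\zeta))$. So
$\alpha\in L_p\cup L^*$, and (V3) applies.

\medskip
\noindent\emph{Reductions for (1) and (2).} Let $u\in X_s$ have level
$\alpha<\xi$, and let $Z$ be $C_\xi$ or a member of $A_s$ containing $\xi$.
Put $\epsilon:=Z(\alpha)$.

Suppose that the pair $\alpha<\xi$ is exceptional. Then $Z\notin A_p$. In
the completion, every point with level in $(\beta_\lambda,\eta^*]$ has the
value $[\infty]_{\xi'}$ at each $\xi'\in L_q\setminus\delta_\lambda$. By
Lemma \ref{active}, $Z$ contains $\eta^*$ or misses $I_\lambda$. So either
$\epsilon\le\eta^*$, or $\epsilon\in L_q$ and
$u^\epsilon=[\infty]_\epsilon$. In both cases $u$ respects $Z$ at $\xi$.

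From now on the pair is nonexceptional, so $\epsilon\in L$ by Lemma
\ref{closed}. By $(*)$, if a shadow of $x$ fails to respect $Z$ at $\xi$,
then so does $x$. We also note:
\begin{enumerate}
\item[$(\dagger)$] If $\xi\in L_q$, $u\in X_p$, $\alpha\in I_\mu$, and
$\epsilon\ge\delta_\mu$, then $u$ respects $Z$ at $\xi$, provided that $Z$
is $C_\xi$ or is in $A_q$.
\end{enumerate}
For $\epsilon=Z(\delta_\mu)\in L_q$. If $\epsilon\le\mu$, then $u^\epsilon$
is $\bar u$ or a shadow of it. If $\epsilon>\mu$, then $\epsilon=Z(\mu)$, and
the required equation is the one satisfied by $\bar u$ in $q$.

\medskip
\noindent\emph{Requirement (1).} Here $Z=C_\xi$, and we may assume that
$u\in X_p\cup X_q$.

Let $\xi\in L_q$. If $u\in X_q$, use $q$. Otherwise $\alpha\in I_\mu$ with
$\mu<\lambda$, and by $(\dagger)$ we may assume that $\epsilon<\delta_\mu$.
Then $\epsilon=C_\mu(\alpha)$, so $\overline{u^\epsilon}=\bar u$ in $p$, and
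(V1) applies.

Let $\xi\in L_p\setminus R$. If $u\in X_p$, use $p$. Otherwise let
$\mu:=R(\alpha)=M(\alpha)$. If $\epsilon\ge\mu$, then by (V2) the equation is
the one satisfied by $\bar u$ in $p$. If $\epsilon<\mu$, then
$\epsilon=C_\mu(\alpha)$ by Lemma \ref{elem}(1). So
$\overline{u^\epsilon}=\bar u$ in $q$, and (V2) applies.

Let $\xi\in L^*$ and $\gamma:=\gamma(\xi)$. Then $\epsilon=C_\gamma(\alpha)$.
By the previous paragraph, $u^\epsilon$ is in $X_p\cup X_q$ and has the same
value at $\gamma$ as $u$. For such points, the value at $\gamma$ determines
the value at $\xi$.

\medskip
\noindent\emph{Requirement (2).} Suppose that it fails for $N\in A_s$. Take a
failure with $\xi$ least, and then with $u\in X_s$ of maximal level
$\alpha$. By $(*)$ and Lemma \ref{reduce}, $u\in X_p\cup X_q$ and
$\alpha\in C_\xi$. Also $\alpha<\epsilon<\xi$, so $\alpha\notin N$.

If $N\in A_p$, then $\xi\in L_p$ and $\epsilon=N(M(\alpha))$. The equation is
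the one satisfied in $p$ by $u$, or by $\bar u$ if $u\in X_q$. So
$N\in A_q$.

Suppose that $\xi\in L_q$. Then $u\notin X_q$, so
$\alpha\in M\cap I_\mu\cap C_\xi$ for some gap $\mu$. By Lemma
\ref{active}(1,2) and the fact that $\alpha\notin N$, the model $N$ is not
active at $\mu$. So $\epsilon\ge\delta_\mu$, contradicting $(\dagger)$.

Thus $\xi\in I$, and $M\le N$. Let $\gamma:=\xi$ if $\xi\in L_p$, and
$\gamma:=\gamma(\xi)$ if $\xi\in L^*$. By Lemma \ref{Lstar}(3),
$\gamma\in M\cap N$. Write $\alpha=c_\gamma(j)$, so $j\notin N$.

Assume that $M\cap N$ meets $[\alpha,\gamma)$. Then $M\cap N$ meets
$[j,\ot(C_\gamma))$, so $M(j)\in N$ by Lemma \ref{compare}(1). Hence
$\alpha\notin M$, $u\in X_q$, and $\mu:=M(\alpha)=c_\gamma(M(j))$ is in
$N\cap R$. So $\epsilon\le\mu$, and $\overline{u^\epsilon}=\bar u$ in $q$.
By (V2), $u$ respects $N$ at $\xi$, a contradiction.

Assume that $M\cap N$ misses $[\alpha,\gamma)$. The set
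$L_q\cup\{\lambda\}$ is closed under $\beta\mapsto(M\cap N)(\beta)$, as one
sees by applying $M(\cdot)$ and $N(\cdot)$ alternately. Since
$\gamma\notin L_q$, it follows that $\alpha\notin L_q$. So $u\in X_p$ and
$j\in M\setminus N$. By Lemma \ref{newlevel}, $\epsilon\in L^*$ and
$\gamma(\epsilon)=\gamma$. Let $x:=u^\gamma$. If $x\ne o_\gamma$, then
$u^\epsilon=[x]_\epsilon$, whose value at $\xi$ is $u^\xi$. If $x=o_\gamma$,
then $u^\epsilon=o_\epsilon$ and $u^\xi=o_\xi$, and
$o_\epsilon^\xi=o_\xi$. The last equation holds by (V3) if $\xi\in L^*$, and
by Lemma \ref{Lstar}(2) if $\xi=\gamma$. This is the final contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{amalg}]
We check that $s\le p,q$. Clause (a) of Definition \ref{poset} is clear, and
(c) holds by Proposition \ref{promise}(1,2). For (b), a point $u\in X_q$ has
the type of $\bar u$ over $X_p$, and a shadow of $x$ has the type of $x$ over
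$X_p$. A point $x\in X_p$ and its shadows have the type of $\bar x$ over
$X_q$, since their values at levels in $L_q\cap\ell(\bar x)$ are shadows.
Shadows of $\infty$ have empty type over $X_q$.

In particular, $z$ has the same type over $X_q$ as
$\bar z=\bar y=y^{M(\ell(y))}$. By Lemma \ref{extend}(1), we can replace $s$
by a condition.
\end{proof}

\part{Arbitrary Heights}

\section{The consistency result}

Work in $V[G]$, with $X$ as in Theorem \ref{space}. We use the standard fact
that an ordinal valued function $r$ on a Hausdorff space is the
Cantor--Bendixson rank provided that each point $z$ has a neighborhood whose
other points have smaller $r$, and for each $\alpha<r(z)$, every neighborhood
of $z$ contains another point $z'$ with $r(z')\ge\alpha$.

\begin{thm}
For every $\eta$ with $0<\eta<\omega_4$, there is an $\eta$-space.
\end{thm}

\begin{proof}
Collapsing all levels from $\eta'$ on to a single point turns an
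$\eta$-space into an $\eta'$-space, for any nonzero $\eta'<\eta$, since
closed maps preserve (P3). Suppose that $\eta<\omega_4$ is the least
counterexample. Then $\eta>\lambda$. List the nonzero ordinals below $\eta$
as $\langle\eta_j:j<\lambda\rangle$, and let
$\sigma_j:=\sum_{i<j}\eta_i$. As $\sigma_\lambda\ge\eta$, it suffices to
construct a $\sigma_\lambda$-space.

For each $j$, fix an $\eta_j$-space $K_j$ whose set of isolated points is
$\omega$. For $v\in X_{j+1}$, let $K_v:=K_j$. The sets $U_v\cap U_x$ for
$x\in X_j$, together with $X\setminus U_v$, partition $X\setminus\{v\}$ into
countably many compact open sets. Infinitely many of them contain a point of
$U_v\cap X_j$. Grouping the pieces at most two at a time, we obtain a locally
constant map $f_v:X\setminus\{v\}\to\omega$ with compact fibers which is a
bijection on $U_v\cap X_j$.

Let $Z$ be the set of $(x,y)\in X\times\prod_vK_v$ such that for each $v$,
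$y_v=f_v(x)$ if $x\ne v$, and $y_v\notin\omega$ if $x=v$. Since the fibers of
$f_v$ are compact, $Z$ is closed, and hence compact. Let $\pi:Z\to X$ be the
projection. The fiber over $v\in X_{j+1}$ is a copy of
$K_j\setminus\omega$, and all other fibers are singletons. Basic
neighborhoods of $(x,y)$ are obtained by restricting the first coordinate
and, if $x$ has successor level, the coordinate $y_x$.

Let $r(x,y):=\sigma_j$ if $\ell(x)=j$ is not a successor. If $\ell(x)=j+1$,
let $r(x,y):=\sigma_j+\xi$, where $\xi$ is the rank of $y_x$ in $K_j$. The
largest value of $r$ on the fiber over a point of level $j$ is $\sigma_j$. So
each point has a neighborhood whose other points have smaller $r$. The
second requirement on $r$ is clear, except when $x\in X_{j+1}$ and $y_x$ has
rank $1$. In that case, a neighborhood of $y_x$ contains infinitely many
isolated points, and a neighborhood of $x$ contains all but finitely many
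points of $U_x\cap X_j$. So each neighborhood of $(x,y)$ contains the whole
fiber over some point of level $j$. Thus $r$ is the Cantor--Bendixson rank,
and the levels have the required sizes.

For (P3), let $Y\subseteq Z$ contain the closures of its countable subsets,
and let $z$ be in the closure of $Y$. For any closed neighborhood $W$ of $z$,
the set $\pi[Y\cap W]$ contains the closures of its countable subsets. So it
is closed and contains $\pi(z)$. Hence $z$ is in the closure of
$Y\cap\pi^{-1}(\pi(z))$. As the fiber satisfies (P3), $z\in Y$.

It remains to choose the distinguished points. If $j$ is not a successor, use
the point over $o_j$ at level $\sigma_j$. At level $\sigma_j+\xi$, where
$0<\xi\le\eta_j$, use the point over $o_{j+1}$ given by the distinguished
point of level $\xi$ in $K_j$. Consider a level of uncountable cofinality
below $\sigma_\lambda$. If it is of the second kind, the required club comes
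from $K_j$, because the fiber is closed. If it is $\sigma_j$ with $j$ a limit
ordinal, use the club $\{\sigma_i:i\in\lim(D_j)\}$. The closure of the
corresponding points lies in $\pi^{-1}[U_{o_j}]$. At the top level any club
will do.
\end{proof}

Every limit ordinal $\theta<\omega_4$ has the form $\omega\cdot\eta$ with
$0<\eta<\omega_4$. So in $V[G]$ there is a PCF space on $\theta+1$, and
Theorem 1 is proved.

\end{document}
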